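\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbf R}
\newcommand{\DD}{\mathbf D}
\newcommand{\FF}{\mathbf F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Area controls the $L^1$ norm of the curvature of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

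\begin{document}

\begin{abstract}
For minimal surfaces in a ball of $\RR^3$, and more generally for stationary integral $2$-varifolds, the area alone gives an interior $L^1$ bound for the second fundamental form. No assumption is made on density, genus, index or multiplicity. The exponent is optimal, and the estimate fails for surfaces whose mean curvature is only uniformly small. As an application, limits of minimal surfaces have tangent planes of bounded variation.
\end{abstract}

\maketitle

\section{Introduction}

By Allard's theorem \cite{Al}, a varifold with small mean curvature and density ratio near one is a graph with estimates. Bi and Zhou \cite{BZ,BZ2} treated the critical case for surfaces: if the area in the unit ball is close to $\pi$ and $\int|\vec H|^2$ is small, then $\int|A|^2$ is small in a smaller ball. The compactness and rigidity results of \cite{BZ} hold as long as the density ratio stays away from two. They stop there because of small catenoidal necks and Lawson's surfaces of large genus.

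From density two on, the known curvature estimates for minimal surfaces need a further hypothesis, such as bounded genus \cite{CS,Il}, stability \cite{Sc} or a minimizing property \cite{NV1,Li}. It is natural to ask what the area controls by itself. If Scherk's singly periodic surface is scaled to have period $\eps$, its area in the unit ball stays bounded while $\int|A|^p\approx\eps^{1-p}$. So the most one can hope for is an $L^1$ bound, like the Hessian bound of Naber and Valtorta for Yang--Mills connections \cite{NV2}. We prove this bound in $\RR^3$.

\begin{theorem}[\textbf{$L^1$ a priori estimate}]\label{main}
For every $\Lambda$ there is $C(\Lambda)$ such that every stationary integral $2$-varifold $V$ in $B_2\subset\RR^3$ with $\mu_V(B_2)\le\Lambda$ satisfies
\[
\int_{B_1\cap\operatorname{reg}V}|A|\,d\mu_V\le C(\Lambda).
\]
In particular this holds for every properly immersed minimal surface in $B_2$ of area at most $\Lambda$.
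\end{theorem}

Recent work on stationary varifolds of higher multiplicity \cite{BDD,KMW,O1,O2} concerns the size of the singular set. By the preprints \cite{O1,O2}, $\operatorname{reg}V$ has full measure. We do not use these results. To our knowledge Theorem \ref{main} is new already for smooth embedded surfaces.

\begin{corollary}\label{cor}
\begin{enumerate}[(1)]
\item If $V$ is a varifold limit of properly immersed minimal surfaces in $B_2$ of area at most $\Lambda$, then its tangent plane has bounded variation, in the sense that
\[
\Big|\int P\,D_X\phi(X,P)\,dV(X,P)\Big|\le C(\Lambda)\sup|D_P\phi|,\qquad\phi\in C^1_c(B_1\times G(3,2)).
\]
\item A properly immersed minimal surface in $\RR^3$ with quadratic area growth satisfies $\int_{B_R}|A|=O(R)$.
\end{enumerate}
\end{corollary}

The main difficulty lies near a plane of higher multiplicity. There we obtain a Schauder type estimate for any number of sheets.

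\begin{theorem}[\textbf{Estimate near a multiple graph}]\label{flatintro}
For every $Q$ there are $\sigma_0>0$ and $C$ such that the following holds. Let $\gamma$ solve the minimal surface equation on $D_2$ with $|D\gamma|\le\sigma_0$. Let $V$ be a stationary integral $2$-varifold in $D_2\times\RR$ of mass at most $4\pi(Q+\frac12)$, supported in $\{|x_3-\gamma|\le\sigma\}$ with $\sigma\le\sigma_0$. Then
\[
\int_{(D_1\times\RR)\cap\operatorname{reg}V}(|A|-|A_\gamma|)_+\,d\mu_V\le C\sigma|\log\sigma|^{10(Q-1)}.
\]
\end{theorem}

Unlike the estimate of \cite{BZ}, Theorem \ref{main} does not survive a perturbation of the equation.

\begin{remark}\label{example}\rm
There are embedded surfaces of bounded area with $\|\vec H\|_{L^\infty}\to0$ and $\int_{B_1}|A|\to\infty$. Put $\varrho=\eps^2|\log\eps|^{-1/2}$. Around each $z_0\in\eps\mathbf Z^2$ let $u=\varrho\operatorname{arccosh}(|z-z_0|/\varrho)$ for $\varrho\le|z-z_0|\le\eps/4$, and cut $u$ off to a constant before $|z-z_0|=\eps/3$. The graphs of $\pm u$ form a smooth surface with $|\vec H|\le C\varrho\eps^{-2}\to0$ and $\int|A|\ge c\eps^{-2}\varrho\log(\eps/\varrho)\to\infty$.
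\end{remark}

So it is not enough to bound the sum of the neck sizes. One has to show that the necks mostly gather along curves where sheets cross at a controlled angle, and that the deviation from an exact crossing is summable over all locations and scales. For the first point we use Wolff's theorem that plane harmonic measure lives on a set of $\sigma$-finite length \cite{Wo}. For the second, the monotonicity formula gives only square summability. We improve it by using the order of the sheets: necks can only pull, and their forces act on the gaps between the sheets through a Cartan matrix, whose inverse is positive.

The decomposition by density pinching follows Jiang, Naber and Valtorta \cite{JN,NV1,NV2}. The linearization at a union of half-planes goes back to \cite{KNS,Si}, and with multiplicities to \cite{Wi}. The use of a curved center comes from Almgren \cite{Am}, and the use of the top of a varifold as a viscosity subsolution from Sch\"atzle \cite{Sch}. The limiting density in Section \ref{sec:blow} is a form of Weiss's energy \cite{We}. The Cartan matrix is familiar from gluing constructions such as \cite{Tr}.

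The paper is organized as follows. Section \ref{sec:flat} collects facts on varifolds near a minimal graph. Section \ref{sec:force} estimates the forces between sheets, and Section \ref{sec:junction} sums these estimates along a junction. Section \ref{sec:blow} studies blow-up limits. The theorems are proved in Section \ref{sec:proof}.

We use the following notation.
\begin{align*}
X=(z,x_3)&\in\RR^2\times\RR,\qquad D_r(z),\ B_r(X)=\text{open disc, open ball},\\
\mu,\ M,\ \nabla&=\text{weight measure, support and tangential gradient of }V,\\
\textstyle\int_Ef\,d\mu&=\textstyle\int_{E\times\RR}f\,d\mu\quad\text{for }E\subset\RR^2,\\
\cA(p)&=p/\sqrt{1+|p|^2},\qquad L(t)=\log(e/t),\qquad\Phi_K(t)=tL(t)^K.
\end{align*}
The Euclidean derivative is $D$, and $\lambda\DD$ is the concentric dilate of a disc $\DD$.

\section{Stationary varifolds near a minimal graph}\label{sec:flat}

From now on $V$ is a stationary integral $2$-varifold in a bounded open set $O\subset\RR^3$, with area ratios at most $\Lambda$. Fix $\rho>0$. Put $a(X)=|A|(X)$ if $M\cap B_\rho(X)$ is a single smooth graph on which $|A|\le1/(10\rho)$, and $a(X)=0$ otherwise. Let $\cC<\infty$ be the least constant such that
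\begin{equation}\label{C}
\int_{B_r(X)}a\,d\mu\le\cC r\qquad\text{whenever }B_{2r}(X)\subset O.
\end{equation}
Our aim is to bound $\cC$. Constants may depend on $\Lambda$ and on the number of sheets, but never on $\rho$ or $\cC$. When a part of $V$ is separated from the rest over some region, we treat it as a varifold in its own right, keeping $a$ and $\cC$.

\begin{definition}\rm
$V$ is \emph{flat} over a disc $\DD$ of radius $r$, with \emph{center} $\gamma$, \emph{height} $H$, \emph{slope} $\sigma=H/r$ and \emph{tilt} $\kappa$, if $\gamma$ solves the minimal surface equation on $2\DD$, $|D\gamma|\le\kappa$, and $h=x_3-\gamma$ satisfies $|h|\le H$ on $M$ over $2\DD$. We then put
\[
\cK(E)=\int_E(a-|A_\gamma|)_+\,d\mu .
\]
\end{definition}

For small $\sigma$ and $\kappa$, compactness and the constancy theorem give $V$ an integer number $q$ of sheets. This number does not change when we pass to a smaller disc through discs of small slope. All subdiscs of small slope below arise in this way. In the rest of this section $\sigma$ and $\kappa$ are small.

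The level sets of $h$ are minimal, and their unit normal $N$ satisfies $D_NN=(D\log|Dh|)^\top$. Hence $P\mapsto\dv_P(Dh/|Dh|^2)$ vanishes to second order at $P=N^\perp$. With $\varpi=|Dh|^{-2}$ and $r=1$, the first variation formula gives
\begin{equation}\label{eqh}
\Big|\int\varpi\nabla h\cdot\nabla\phi\,d\mu\Big|\ls\|D^2\gamma\|_{L^\infty(\operatorname{spt}\phi)}\int|\phi||\nabla h|^2d\mu .
\end{equation}
The usual cutoff, the logarithmic cutoff, and Moser iteration with the Michael--Simon inequality now give, for $s\le r$ and $|t|\ls H$,
\begin{equation}\label{cacc}
\int_{D_r}|\nabla h|^2\ls H^2,\quad\int_{D_s}|\nabla h|^2\ls\frac{H^2}{\log(2r/s)},\quad\sup_{D_{r/2}}|h-t|^2\ls r^{-2}\!\int_{D_r}|h-t|^2 .
\end{equation}
Here integrals and suprema are over $M$, and other fixed ratios of radii may be used.

We use the Lipschitz approximation of Almgren and Brakke in Menne's form \cite{M1}, \cite[5.7]{M2}. There the exceptional set is bounded by the measure of the set where the maximal function of the tilt is large. Besicovitch's covering theorem turns this into the following statement.

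\begin{lemma}[\textbf{Sheets}]\label{lip}
Let $V$ be flat with $q$ sheets, and let $R\Subset R'\Subset2\DD$ be of fixed relative size. There are uniformly Lipschitz functions $u_1\le\dots\le u_q$ on $R$, with $w_j=u_j-\gamma$ bounded by $H$, and a set $\Sigma\subset R$ with the following properties. Over $R\setminus\Sigma$ the varifold is the sum of the graphs and $M$ is their union. Moreover
\[
|\Sigma|_V:=|\Sigma|+\mu(\Sigma\times\RR)\ls\mu\{X\in R'\times\RR:|\nabla x_3|>\lambda_0\},
\]
where $\lambda_0>0$ depends only on $q$ and $\Lambda$.
\end{lemma}

In particular $|\Sigma|_V+\sum\int_R|Dw_j|^2\ls\int_{R'}|\nabla h|^2d\mu$. Sheets over overlapping regions can be patched by a partition of unity, the new $\Sigma$ being the union of the old ones.

\begin{lemma}[\textbf{Splitting}]\label{split}
Let $V$ be flat at unit scale and $|Dg|\ls1$. Suppose that $\int_R|\nabla g|^2d\mu+|\Sigma|_V\ls b^2$ is small, and that on the $j$-th sheet $g$ is within $Cb$ of a constant $k_j$ in $L^1(R)$. Then $\dist(g,\{k_j\})\ls bL(b)^{1/2}$ on $M$ over any fixed compact subset of $R$.
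\end{lemma}

\begin{proof}
Let $X\in M$, and put $f=(1-|g-g(X)|/\ell)_+$ for some $\ell>0$. For a fixed small $c$, the monotonicity formula with weight $f$ gives
\[
\pi\le c^{-2}\int_{B_c(X)}f\,d\mu+\int_{B_c(X)}\frac{|\nabla f|}{|X'-X|}\,d\mu(X').
\]
Split the last integral at radius $b$. It is at most $CbL(b)^{1/2}/\ell$. If $\ell$ is a large multiple of $bL(b)^{1/2}$, then $|g-g(X)|\le\ell$ on a definite part of some sheet.
\end{proof}

The next measure records the force on the outermost sheets. It does not depend on the center, so it can be added over discs of very different sizes.

\begin{lemma}[\textbf{Contact measure}]\label{omega}
If $V$ is flat over $\DD$, there is a measure $\omega\ge0$ on $\frac74\DD$ with the following property. For every disc $\DD'$ with $2\DD'\subset2\DD$ over which $V$ is flat with center $\gamma'$, height $H'$ and small slope and tilt, and every $\zeta$ supported in $\frac74\DD'\cap\frac74\DD$,
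\begin{equation}\label{om}
\Big|\int\zeta\,d\omega+\int D\cA(D\gamma')D(u_q-u_1)\cdot D\zeta\Big|\ls H'^2\|D\zeta\|_\infty .
\end{equation}
In particular $\omega(\frac32\DD')\ls H'$ when $\frac74\DD'\subset\frac74\DD$.
\end{lemma}

\begin{proof}
Let $T_\eps(z)=\max_{(z',t)\in M}(t-|z-z'|^2/2\eps)$. It is semiconvex. A graph touching it from above has a translate touching $M$ from above. By the maximum principle \cite{SW}, $T_\eps$ is a viscosity subsolution, so $\dv\cA(DT_\eps)\ge0$ in distributions. Let $\mathbf a^+$ be a weak limit of $\cA(DT_\eps)$.

For almost every $z\notin\Sigma$, the point $z$ has density zero for $\Sigma$, and $M$ is tangent at its top point over $z$ to the graph of $u_q$. The maximizer $z'$ then satisfies $(z'-z)/\eps\to Du_q(z)$. Hence $\mathbf a^+=\cA(Du_q)$ almost everywhere off $\Sigma$. Define $\mathbf a^-$ in the same way from below, and put $\omega=\dv(\mathbf a^+-\mathbf a^-)$. Taylor's formula and \eqref{cacc} give \eqref{om}.
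\end{proof}

We also need a density that ignores the curvature of the center. Use the coordinates $(z,t)$ with $t=h$, and let $\nu$ be the unit normal of $V$ in these coordinates. For $X_0=(z_0,t_0)$ freeze the metric to $|dz|^2+(dt+D\gamma(z_0)dz)^2$. A subscript $0$ refers to this metric. Put
\[
\Theta(X_0,r)=r^{-2}\int\chi\big(|X-X_0|_0^2/r^2\big)\,d\mu_0,\qquad\chi(s)=\tfrac5\pi(1-s)_+^4 .
\]
For $\gamma=0$ this is the usual smoothed density ratio. It is then monotone for every $V$, and (ii) below holds on balls with no error term. Define the signed measure
\[
\mathfrak e=z_\#\mu-\sum_j\Big(\sqrt{1+|D\gamma|^2}+\cA(D\gamma)\cdot Dw_j\Big)dz .
\]
Up to a measure of mass $O(|\Sigma|_V)$ it equals $\sum G(z,Dw_j)dz$, where $G$ is smooth and $G(z,p)=\frac12|p|^2(1+O(\kappa+|p|))$. Since $\dv\cA(D\gamma)=0$, another choice of sheets changes $\int\phi\,d\mathfrak e$ by $O(H^3\|D\phi\|_\infty)$.

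\begin{lemma}[\textbf{Relative monotonicity}]\label{mono}
Let $V$ be flat over $D_r(z_0)$, with $|h-t_0|\le H$ and $r|D^2\gamma|\le\kappa'$.
\begin{enumerate}[(i)]
\item For $r=1$ and $Y=(Y_z,Y_t)$ supported over $D_{3/2}$,
\[|\delta_0V(Y)|\ls\kappa'\big(H^2\|Y\|_{C^1}+H\|D_zY_t\|_\infty\big).\]
\item $r\partial_r\Theta(X_0,r)\ge cr^{-4}\int_{D_{r/2}}|\nu\cdot(X-X_0)|^2d\mu-C\kappa'H^2/r^2$.
\item With $\chi,\chi'$ evaluated at $|z-z_0|^2/r^2$,
\[r^2(\Theta-q)=\int\chi\,d\mathfrak e+r^{-2}\sum_j\int\chi'\,(w_j-t_0)^2dz+O\big((\kappa+H/r)H^2\big).\]
\item $\sup_{D_{r/4}}|h-t_0|^2\ls\int_{D_{3r/2}}|\nabla h|^2d\mu+r^2(q-\Theta)_++(\kappa+H/r)H^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r=1$. The true and frozen area integrands of a graph $t=w(z)$ differ by $\alpha(z)+\beta(z)\cdot Dw+R(z,Dw)$. Here $\dv\beta=0$, $|R|+|R_z|\ls\kappa'|p|^2$ and $|R_p|\ls\kappa'|p|$. The first two terms have no first variation. With $\xi=Y_z(z,w)$ and $\eta=Y_t(z,w)$, that of the third is
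\[\int R\dv\xi+R_z\cdot\xi+R_p\cdot(D\eta-D\xi^TDw).\]
Replacing the sheets by $V$ changes the difference of the two first variations by $O(\kappa'|\Sigma|_V\|Y\|_{C^1})$. This proves (i). The usual monotonicity computation with $Y=\chi\cdot(X-X_0)$ gives (ii), since $|D_zY_t|\ls H$.

For (iii), let $z'$ be the frozen orthogonal projection of $X-X_0$ to $\{t=0\}$, and $J$ its Jacobian on a sheet. Then $\int\chi(|z'|^2)J\,dz=1$, and the frozen area element is $J+G(z_0,Dw_j)$. Also $|X-X_0|_0^2=|z'|^2+\varpi(z_0)(t-t_0)^2$. Expanding $\chi$ and adding the part over $\Sigma$ gives (iii). Finally (iv) follows from (iii) and \eqref{cacc}.
\end{proof}

\section{Forces between the sheets}\label{sec:force}

Write $z=(y,x)$ and $R=(-10,10)\times(\frac1{10},10)$. Let $V$ be flat near $R$ with $q$ sheets, small slope and tilt, and $|D^2\gamma|\ls\kappa'$. Let $l_1(y)$, $l_2(y)$ be affine functions, with $l_1$ small. Put
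\[
s=x-l_1,\qquad g=(h-l_2)/s,\qquad g_j=(w_j-l_2)/s .
\]
Thus $g$ is constant on the half-planes bounded by the line $\{x=l_1,\ t=l_2\}$. Assume $|g|+|l_2|+|l_2'|\ls\sigma\le1$. Assume also that for some constants $k_1\le\dots\le k_q$ and small numbers $\beta\ls b\ls\sigma$,
\[
\int_R|\nabla g|^2d\mu+|\Sigma|_V\le b^2,\qquad\sum_j\|g_j-k_j\|_{L^{3/2}(R)}+b^2+\sigma\kappa'^{1/12}\ls\beta .
\]
By the Poincar\'e inequality $\|g_j-k_j\|_{W^{1,2}}\ls b$. The force across the $i$-th gap is the distribution
\[
m_i=\sum_{j>i}\dv\cA(Du_j),\qquad0\le i\le q .
\]

\begin{lemma}\label{box}
Fix $R'\Subset R$. Put $\epsilon=b^{13/12}+\sigma\kappa'^{1/12}$. Let $\phi$ be supported in $R'$ with $\|\phi\|_{W^{2,3}}\ls1$.
\begin{enumerate}[(i)]
\item $\int_{R'}|\nabla g|^2d\mu\ls\beta bL(b)^{1/2}$ and $\int_{R'}|\nabla g|\,d\mu\ls\beta$.
\item $|m_0(\phi)|\ls\epsilon$, and $|m_i(\phi)|\ls\min\{b,\,b^2/(k_{i+1}-k_i)\}+\epsilon$ for $0<i<q$.
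\item If $\phi\ge0$, then $m_i(\phi)\ge-C\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. The equation for $g$.} Put $\epsilon_0=b^2+\sigma\kappa'$. We have $s^2\nabla g=s\nabla(h-l_2)-(h-l_2)\nabla s$. The functions $s$ and $l_2$ are harmonic on $V$, and $|D\varpi|\ls\kappa'$. So \eqref{eqh} gives $|\int\varpi s^2\nabla g\cdot\nabla\psi\,d\mu|\ls\sigma\kappa'\|\psi\|_\infty$ for all Lipschitz test functions $\psi$.

Fix $z_0\in R$, and put $p(t)=D\gamma(z_0)+Dl_2+tDs$ and $\mathbf A(z,t)=s^2D\cA(p(t))$. Then $Du_j=p(g_j)+sDg_j+O(\kappa')$. Let $\tilde\mu=\varpi(z_0)^{-1}\varpi s^2(1+|p(g)|^2)^{-1}\mu$. Dividing $\psi$ by $1+|p(g)|^2$ we get
\begin{equation}\label{eqg}
\Big|\int\nabla g\cdot\nabla\psi\,d\tilde\mu\Big|\ls\epsilon_0\|\psi\|_\infty .
\end{equation}
On the $j$-th sheet off $\Sigma$,
\begin{equation}\label{metric}
\nabla f\cdot\nabla f'\,d\tilde\mu=\big[\mathbf A(z,g_j)+O(|Dg_j|+\kappa')\big]Df\cdot Df'\,dz .
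\end{equation}
Next linearize $\cA$ at $D(\gamma+l_2+k_js)$. For a constant symmetric matrix $\mathbf B$ we have $s\dv(\mathbf BD(sf))=\dv(s^2\mathbf BDf)$. Therefore
\begin{equation}\label{mi}
m_i(s\phi)=-\sum_{j>i}\int\mathbf A(z,g_j)Dg_j\cdot D\phi+O(\epsilon_0).
\end{equation}

\emph{Step 2. Proof of (i) and (ii).} With $\psi=\phi\,\xi(g)$, \eqref{eqg} becomes
\begin{equation}\label{star}
\int\phi\,\xi'(g)|\nabla g|^2d\tilde\mu=-\sum_j\int\xi(g_j)\mathbf A(z,g_j)Dg_j\cdot D\phi+O(\epsilon_0\|\xi\|_\infty).
\end{equation}
Integrate by parts, using the primitive of $\xi\mathbf A$ in $t$ that vanishes at $k_j$. The right side is then $O(\beta\|\xi\|_\infty)$. Taking $\xi'=1_S$, we find for every $S\subset\RR$
\[
\int_{R'}1_S(g)|\nabla g|^2d\mu\ls\beta|S| .
\]
With Lemma \ref{split} this gives the first estimate in (i). Off $\Sigma$, the set where $\beta+\dist(g,\{k_j\})\approx2^n\beta$ has mass $O(2^{-3n/2})$ and energy $O(2^n\beta^2)$. Cauchy--Schwarz and summation over $n\ge0$ give the second estimate.

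Taking $\xi=1$ bounds $m_0$, and \eqref{mi} gives $|m_i(\phi)|\ls b$. Now let $\xi$ rise linearly from $0$ to $1$ on $[k_i,k_{i+1}]$. Then $|\xi(g_j)-1_{j>i}|\le|g_j-k_j|/(k_{i+1}-k_i)$, and (ii) follows.

\emph{Step 3. Proof of (iii).} We test with a function of the rank of a sheet. Let $\vartheta=\max\{b,\kappa'\}^{1/12}$. On the space of $(z,t)$ define the measures
\[
n=\sum_j\delta_{g_j(z)}dz,\qquad\mathbf j=\sum_jDg_j\,\delta_{g_j(z)}dz .
\]
Let $\mathbf J$ and $E$ be the images of $(\nabla g\cdot\nabla z)\tilde\mu$ and $|\nabla g|^2\tilde\mu$ under $(z,g)$. A bar denotes mollification with an even kernel at scale $\vartheta^4$ in $z$ and $b\vartheta^2$ in $t$. Put $N=\int_t^\infty\bar n$. Then $D_zN=\bar{\mathbf j}$ and $\partial_tN=-\bar n$.

Let $\xi$ decrease from $1$ to $0$ on $[q-i,q-i+\vartheta]$, with $|\xi'|\ls\vartheta^{-1}$. Use \eqref{eqg} with $\psi=\overline{\phi\,\xi(N)}(z,g)$:
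\begin{equation}\label{rank}
\iint\xi(N)\bar{\mathbf J}\cdot D\phi=\iint\phi\,|\xi'(N)|\,(\bar{\mathbf J}\cdot\bar{\mathbf j}-\bar E\bar n)+O(\epsilon_0).
\end{equation}
Let $\mathbf j'$ be the part of $\mathbf j$ where $z\notin\Sigma$ and $|Dg_j|\le\vartheta^4$. The remaining parts of $\mathbf j$ and $\mathbf J$ have mass $O(b^2\vartheta^{-4})$. By \eqref{metric} and Cauchy--Schwarz, $\mathbf j'$ and the corresponding part of $\mathbf J$ contribute at most $(1+C\vartheta^4)\bar E\bar n$ to $\bar{\mathbf J}\cdot\bar{\mathbf j}$. Also $\bar n\ls(b\vartheta^2)^{-1}$, and the mollifications of $|\mathbf j|$ and $|\mathbf J|$ are $O(\vartheta^{-6})$. So the integral on the right of \eqref{rank} is at most
\[
C\vartheta^{-1}\big(\vartheta^4b^2(b\vartheta^2)^{-1}+b^2\vartheta^{-10}\big)\ls b\vartheta .
\]

Let $\Xi'=\xi$. The left side of \eqref{rank} equals $\iint\mathbf AD_z\Xi(N)\cdot D\phi+O(b\vartheta)$. Put $N_0=\#\{j:g_j>t\}$. The function $\int|N-N_0|\,dt$ has $L^2$ norm $O(b\vartheta^2)$. After an integration by parts we may therefore replace $N$ by $N_0$. This gives $\sum c_j\int\mathbf A(z,g_j)Dg_j\cdot D\phi$, where $c_j=1$ for $j>i$, $0\le c_i\le\vartheta$, and $c_j=0$ for $j<i$. Since $b\vartheta\ls\epsilon$, \eqref{mi} proves (iii).
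\end{proof}

\section{Curvature estimate along a junction}\label{sec:junction}

We will prove the following statement by induction on $Q$.

\medskip
\noindent$(\mathrm P_Q)$ \emph{If $V$ is flat over $\DD$ with at most $Q$ sheets and with $\sigma,\kappa$ small enough, then $\cK(\DD)\ls(1+\cC)HL(\sigma)^{10(Q-1)}$.}
\medskip

A \emph{fan} is a finite sum of half-planes with a common boundary line, its \emph{axis}. We fix a fan $\FF_0$ and treat two cases together.

\emph{Case} (N). $\FF_0$ is a stationary fan of density $\Theta_0$ which is not a plane, and its axis is the $y$-axis. Its distinct half-planes are called \emph{wings}. A wing has a multiplicity $q$, and Euclidean coordinates $(y,x,t)$ in which it is $\{x>0,\ t=0\}$. We put $\sigma=1$, $\kappa=0$, $\gamma=0$ and $h=t$. We assume $(\mathrm P_q)$ for the largest $q$.

\emph{Case} (F). $V$ is flat with $Q$ sheets, $z=(y,z_2)$ and $t=h$. There are two wings $x=\pm z_2>0$, with $q=\Theta_0=Q$. On each wing $\FF_0$ consists of the graphs $t=\sigma(c_0y+k^0_jx)$, where the fixed numbers $k^0_1,\dots,k^0_Q$ depend on the wing and are not all equal. We assume $(\mathrm P_{Q-1})$.

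Let $p$ be the exponent of $L$ in the assumed statement. Let $R_0=10^5$, and let $A_0$ be large depending on $\FF_0$. In this section constants also depend on $\FF_0$ and $A_0$.

\begin{proposition}\label{junction}
For every $\eps>0$ there are $\eta,c>0$ and $C$ such that the following hold.

{\rm(N)} Let $V$ be $\eta$-close to $\FF_0$ as a varifold in $B_{4R_0}$, with $\Theta(\cdot,R_0)\le\Theta_0+\eta$ on $B_{R_0}$. Then there are finitely many balls $B^i$, with sum of radii at most $C$, such that $\Theta(X,r)\le\Theta_0-\eta$ whenever $B_r(X)\subset2B^i$, and
\[\int_{B_1\setminus\bigcup B^i}a\,d\mu\le\eps(1+\cC).\]

{\rm(F)} Let $V$ be flat over $D_{2R_0}$ with height $A_0\sigma$, where $\sigma,\kappa\le c$. Suppose that its sheets are within $\eta\sigma$ of $\FF_0$ in $L^2$, and that $\Theta((z,t),R_0)\le Q+\eta\sigma^2$ for $|z|\le R_0$, $|t|\le A_0\sigma$. Then there are finite families $\cI,\cG$ of discs $\DD'\subset D_{100}$, over which $V$ is flat with center $\gamma+\mathrm{const}$ and slope in $[c\sigma,C\sigma]$, such that
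\begin{gather*}
\cK\Big(D_1\setminus\bigcup_\cI\tfrac15\DD'\setminus\bigcup_\cG\DD'\Big)\le C(1+\cC)\sigma L(\sigma)^{p+2},\\
\sum_\cI H'\le\eps\sigma,\qquad\sum_\cG H'\le C\sigma L(\sigma)^4,\qquad\sum_\cG\omega(\tfrac32\DD')\le C\sigma,
\end{gather*}
and every disc of $\cG$ is $c$-deficient.
\end{proposition}

Here a disc $\DD'$ of radius $r'$, height $H'$ and slope $\sigma'$ is called \emph{$c$-deficient} if $\Theta((z,t),r'/4)\le Q-c\sigma'^2$ for all $z\in\overline{\DD'}$ and $|t|\le H'$, with $t$ measured from its center.

\begin{proof}
A fan near $\FF_0$ is described on each wing by its axis $\Gamma=\{x=l_1(y),\ t=l_2(y)\}$ and by functions $\ell_j=l_2+k_j(x-l_1)$ with $k_1\le\dots\le k_q$. Call it \emph{$\lambda$-close} if all $D\ell_j$ are within $\lambda\sigma$ of those of $\FF_0$. Two non-parallel half-planes determine the axis. So at unit scale the distance between two such fans satisfies
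\begin{equation}\label{nondeg}
\max\|\ell_j-\tilde\ell_j\|\approx\max\big(|k_j-\tilde k_j|+\sigma\|l_1-\tilde l_1\|+\|l_2-\tilde l_2\|\big),
\end{equation}
the maxima being over all wings and all $j$.

We choose the parameters in the order $\theta,N,\lambda,\tau,T,\psi,\eta$. In case (F), $\sigma$ and $\kappa$ are taken small last. Quantities attached to an interval $I$ are computed after rescaling to $|I|=1$.

\medskip
\emph{Step 1. A tree of intervals.} We construct a family $\cT$ of dyadic subintervals of $I_0=[-1,1]$, each with a fan $\FF'(I)$. The role of the parent's fan for $I_0$ is played by $\FF_0$.

Let $I$ be $I_0$ or a child of an interval of $\cT$. Let $X_I=(y_I,x_I,t_I)$ be the point of the parent's axis over the midpoint of $I$. Let $B(I)$ be the ball of radius $100|I|$ about $X_I$, or in case (F) the vertical cylinder of this radius. Let $\mathbf T(I)$ be the tube of points with $y\in I$ and transversal distance at most $|I|$ from $X_I$. On each wing put
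\begin{align*}
R(I)&=\{|y-y_I|<10|I|,\ \tfrac1{10}|I|<x-x_I<10|I|\},\\
R^\circ(I)&=\{|y-y_I|<|I|,\ \tfrac12|I|<x-x_I<4|I|\}.
\end{align*}
In case (F), property (a) below for the parent and \eqref{cacc} give $|h-t_I|\le A_1\sigma|I|$ on $M\cap\frac32B(I)$, with $A_1$ depending only on $\FF_0$. Define the pinched set
\[
P(I)=\{X\in B(I):\Theta(X,\tau|I|)\ge\Theta_0-\eta\sigma^2\},
\]
restricted in case (F) to $|t-t_I|\le A_1\sigma|I|$. We declare $I$ a \emph{leaf} in three situations:
\begin{itemize}
\item the parent's fan is not $\lambda$-close (a \emph{drift} leaf);
\item $\operatorname{diam}P(I)\le\tau|I|$ (a \emph{thin} leaf);
\item $I$ belongs to a fixed last generation, as late as we like.
\end{itemize}
Otherwise we put $I$ in $\cT$. The leaves partition $I_0$.

For $X\in P(I)$, Lemma \ref{mono}(ii) and the height bounds for the ancestors give
\begin{equation}\label{drop}
\sum_{\substack{r\text{ dyadic}\\ \tau|I|\le r\le R_0/4}}r^{-4}\int_{B_r(X)}|\nu\cdot(X'-X)|^2d\mu(X')\ls(\eta+\kappa/\tau)\sigma^2 .
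\end{equation}
We claim that each $I\in\cT$ has a fan $\FF'(I)$, within $C\psi\sigma$ of the parent's, with the following properties.
\begin{enumerate}[(a)]
\item In case (F), the sheets over $B(I)$ are within $\psi\sigma$ of $\FF'(I)$ in $L^2$. In case (N), $M\cap B(I)$ is within $\psi$ of $\FF'(I)$, and over each $R(I)$ there are $q$ sheets, within $\psi$ of $\FF'(I)$ in $L^2$.
\item $\int_{B(I)}|\nu\cdot(X'-X)|^2d\mu(X')\le\psi^2\sigma^2$ for all points $X$ of the axis in $B(I)$.
\item $P(I)$ is within $\psi$ of the axis, and within $\psi\sigma$ in the $t$ direction.
\end{enumerate}
Indeed, let $\eta\to0$, and in case (F) also $\sigma,\kappa\to0$. Pass to the limit of the varifolds in case (N), and of $(w_j-t_I)/\sigma$ in case (F). By \eqref{drop} the limit is a cone about every limit of pinched points. Two of these are $\tau$ apart, so the limit is a fan. By (a) for the parent and \eqref{nondeg}, it is $C\psi$-close to the parent's fan and has $q$ half-planes on each wing. Its vertices are exactly the points of its axis. Move the axis to pass through the two actual pinched points. Then (a) and (c) follow from convergence, and (b) follows from \eqref{drop}.

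Write $J\sim_NI$ if the lengths of the dyadic intervals $I,J$ have ratio at most $N$ and their distance is at most $N|I|$. Call $I$ \emph{$N$-interior} if all such $J$ are in $\cT$. Any other $I\in\cT$ is near an endpoint of $I_0$, or of a leaf of length at least $c_N|I|$. Hence
\begin{equation}\label{bdry}
\sum_{I\in\cT\text{ not }N\text{-interior}}|I|\le C_N .
\end{equation}
When $N$ is omitted it is a large absolute constant. The sets $R(I)$ have bounded overlap. For interior $I$, the set $R(I)$ is covered by the $R^\circ(J)$ with $J\sim I$.

Let $\phi_I$ be a Whitney partition of unity subordinate to the $R^\circ(I)$. On each wing, patch the local sheets by it. For interior $I$, let $\FF(I)$ be a fan minimizing $d(I)=\sum\|w_j-\ell_j\|_{L^{3/2}(R(I))}$. Define $g$ from its axis, and put
\begin{gather*}
b(I)=\Big(\int_{R(I)}|\nabla g|^2d\mu+|\Sigma\cap R(I)|_V\Big)^{1/2}+\sigma(\kappa|I|)^{1/12},\\
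\beta(I)=d(I)+b(I)^2+\sigma(\kappa|I|)^{1/12},\qquad f(I)=\sum_i|m_i(\phi_I)| .
\end{gather*}
Sums over the wings are understood. For the other $I\in\cT$ put $\FF(I)=\FF'(I)$, $b=\beta=\psi\sigma$ and $f=0$. For all $I\in\cT$ put
\[
\epsilon(I)=b^{13/12}+\sigma(\kappa|I|)^{1/12},\qquad e(I)=\int_{\mathbf T(I)}|\nu\cdot\mathbf e_I|\,(1+|\nabla h|/\sigma)\,d\mu .
\]
Here $\mathbf e_I$ is the direction of the axis of $\FF(I)$, and the last factor is omitted in case (N).

By (b), the Poincar\'e inequality and \eqref{nondeg}, we have $\beta\ls b\ls\psi\sigma$ and $e\ls\psi\sigma$. If $R^\circ(I)$ meets $R^\circ(J)$, then $\FF(I)$ and $\FF(J)$ are within $C(\beta(I)+\beta(J))$ of each other. Moving the axis by $\delta$, as measured in \eqref{nondeg}, changes $|\nabla g|$ by at most a bounded factor and an additive $C\delta$. Lemma \ref{box} applies to every interior $I$.

\medskip
\emph{Step 2. Two estimates for $b$.} Put $S_K(\alpha)=\sum_{I\in\cT}|I|\Phi_K(\alpha(I))$, and fix $K=p+2$. We claim that
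\begin{equation}\label{b}
\sum_\cT|I|b(I)^2\ls\psi^2\sigma^2,\qquad S_{K-1/2}(b)\ls S_K(\beta).
\end{equation}

For $y\in I_0$ choose $X(y)\in P(J)$, where $J$ is the smallest interval of $\cT$ containing $y$. Let $I$ be interior. Let $I_\pm$ be its translates by $\pm300|I|$, and take $y_\pm\in I_\pm$. By (c), the line through $X(y_\pm)$ is close to the axis. For the function $g$ of this line, near $R(I)$,
\[|\nabla g|\ls\sum_\pm|\nu\cdot(X-X(y_\pm))| .\]
By Lemma \ref{lip} and the Poincar\'e inequality, the $L^2$ norm of the right side bounds $d(I)$. By \eqref{nondeg} it also bounds the distance from this line to the axis of $\FF(I)$. So it bounds the first term of $b(I)$. Average over $y_\pm$, sum over $I$, and use \eqref{drop} and \eqref{bdry}. This gives the first estimate.

By Lemmas \ref{lip} and \ref{box}(i), for interior $I$ and any $\delta>0$,
\[
b(I)\ls\sum_{J\sim I}\big(\beta bL(b)^{1/2}\big)^{1/2}(J)\ls\sum_{J\sim I}\big(\delta b+\delta^{-1}\beta L(\beta)^{1/2}\big)(J).
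\]
The function $\Phi_{K-1/2}$ is subadditive near $0$. Apply it, sum, and absorb the first term. This gives the second estimate.

\medskip
\emph{Step 3. The linear estimate.} Put $E=f+b^2/\sigma+\epsilon$. We claim that
\begin{equation}\label{lin}
S_k(\beta)\ls S_k(E)+\Phi_k(\psi\sigma)\qquad\text{for }k=0\text{ and }k=K .
\end{equation}

The part of $M$ in $\mathbf T(I)$ lies in the $\mathbf T(J)$ or over the $R^\circ(J)$, where $J$ runs over the two children. On $R^\circ(J)$ we have $|\nu\cdot\mathbf e_J|\ls|\nabla g|$ and $|\nabla h|\ls\sigma+|\nabla g|$. By Lemma \ref{box}(i) and \eqref{nondeg}, for interior $I$,
\[
e(I)\le\sum_J\Big(\tfrac14e(J)+C\big(\beta(I)+\beta(J)+b(J)^2/\sigma\big)\Big).
\]
Since $\Phi_k(t/4)\le\Phi_k(t)/3$ for small $t$, it follows that
\begin{equation}\label{e}
S_k(e)\ls S_k(\beta)+S_k(E)+\Phi_k(\psi\sigma).
\end{equation}

For a small dyadic $\theta$, let $I^*$ be the ancestor of $I$ of length $|I|/\theta$, and put
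\[
\mathcal B=\sum_{J\in\cT,\ J\subset5I^*,\ |J|\le|I^*|}\big(|J|/|I^*|\big)^{3/2}(\beta+e)(J).
\]
We show that there is $C_0$, independent of $\theta$, with the following property. If $N$ is large and $\lambda,\psi$ (and in case (F) also $\sigma,\kappa$) are small, then every $N$-interior $I$ satisfies
\begin{equation}\label{decay}
\beta(I)\le C_0\theta\mathcal B+N\sum_{J\sim_NI}E(J).
\end{equation}
This implies \eqref{lin}. Indeed, $\Phi_k(\alpha t)\ls\alpha^{3/4}\Phi_k(t)$ for $\alpha\le1$, and $\frac32\cdot\frac34>1$. So the first term of \eqref{decay} contributes at most $C\theta^{3/4}S_k(\beta+e)$ to $S_k(\beta)$. By \eqref{e} this is absorbed for small $\theta$.

Suppose that \eqref{decay} fails along a sequence with $N\to\infty$ and the small parameters tending to $0$. Scale so that $|I^*|=1$ and $y_I=0$. Then $E(J)=o(\mathcal B)$ for each fixed $J$. On each wing put $v_j=(w_j-\ell_j(I^*))/\mathcal B$, with $x$ measured from the axis.

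\emph{The limit is harmonic.} Apply Lemma \ref{box}(iii) to $(\|\phi\|_\infty\pm\phi)\phi_J$. This shows that $m_i=o(\mathcal B)$ locally in the dual of $W^{2,3}$. Linearizing $\cA$ costs $O(b^2+\mathcal B^2+\sigma\kappa')=o(\mathcal B)$, where $\kappa'$ bounds the rescaled $D^2\gamma$. By duality, $v_j$ subconverges in $L^{3/2}_{\rm loc}(\{|y|<1,\ 0<x<1\})$ to a harmonic function, again denoted $v_j$.

\emph{The Dirichlet conditions.} On $R(J)$ the limit is within $C|J|\hat\beta(J)$, in mean, of an infinitesimal fan
\[n_j\cdot c_J(y)+\dot k_{J,j}\,x .\]
Here $\hat\beta=\lim\beta/\mathcal B$, and $c_J$ is an affine $\RR^2$-valued function common to all wings. In case (N), $n_j$ is the unit normal of the wing. In case (F), $n_j=(\mp k_j^0,1)$. The vectors $n_j$ span $\RR^2$.

The coefficients $\dot k_{J,j}$ and $c_J'$ are bounded by a constant times $1+\sum_{J\subset J',\,|J'|\le1}\hat\beta(J')$. Since $\sum|J|^{3/2}\hat\beta(J)\le1$, we get $\int_{x<s}|Dv|\ls s^{1/2}$. In the same way, the distance of $v=(v_j)$ from the subspace $\mathcal L=\{(n_j\cdot c)_j:c\in\RR^2\}$ has mean $O(s^{1/2})$ over $\{x\approx s\}$. Thus $v\in W^{1,1}$, and its trace lies in $\mathcal L$.

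\emph{The Neumann conditions.} Freeze the metric at $X_{I^*}$. Take orthonormal coordinates in which the axis of $\FF(I^*)$ is the $y$-axis, with the $x$ direction still tangent to $\{t=0\}$ in case (F). This affine change tends to the identity, and does not alter the limit $v$.

Let $\zeta(y,x)$ be smooth with small support, independent of $x$ for $x<s$, and such that $\int\zeta(y,0)dy=0$. Let $Z$ be a coordinate vector orthogonal to the axis. Test the first variation with the field equal to $\zeta(y,0)Z$ near the axis and to $\zeta(y,x)Z$ along each wing. In case (F) with $Z$ horizontal, divide by $\sigma$. By Lemma \ref{mono}(i) the result is $o(\mathcal B)$.

Split the integral by a smooth cutoff inside $\{x<s\}$. On the inner part the integrand is $-\zeta_y\,\nu_y\,(\nu\cdot Z)$. Its contribution is bounded by a constant times
\[
\sum_{|J|=s}s^2\Big(e(J)+\mathcal B+\sum_{J\subset J',\,|J'|\le1}\beta(J')\Big)\ls s^{1/2}\mathcal B .
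\]
On the outer part, a sheet $t=kx+w$ contributes the integrand
\[
\mathrm{const}\cdot\zeta_x+(Z_t-kZ_x)\,D\cA(k\,Dx)Dw\cdot D\zeta+O(|Dw|^2).
\]
The first term integrates to zero. The quadratic term and $\Sigma$ contribute $o(\sigma\mathcal B)$. Pass to the limit and then let $s\to0$. We obtain $\sum_jn_j\int Dv_j\cdot D\zeta=0$.

Thus the $\mathcal L$-component of $v$ has constant normal derivative on $\{x=0\}$, and the $\mathcal L^\perp$-component vanishes there. By reflection, $|D^2v|\le C$ near the origin. So on $R(I)$ the function $v$ is within $C\theta^2$ of an infinitesimal fan. The latter is realized by a true fan up to $O(\mathcal B^2/\sigma)=o(\mathcal B)$. Hence $d(I)\le C\theta\mathcal B$ far along the sequence. For large $C_0$ this is a contradiction.

\medskip
\emph{Step 4. The total force.} We claim that
\begin{align}
S_K(f)&\ls S_{K-2/3}(b)+\Phi_K(\sigma),\label{f1}\\
S_0(f)&\ls\big(S_0(\beta)+\sigma\big)/T+\exp(T)\psi^2\sigma+S_0(\epsilon).\label{f2}
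\end{align}
On each wing, for $0<i<q$,
\begin{equation}\label{cartan}
\dv\big(\cA(Du_{i+1})-\cA(Du_i)\big)=2m_i-m_{i-1}-m_{i+1}.
\end{equation}
Write $f_i(I)=m_i(\phi_I)$. Let $G=G_i(I)$ be $k_{i+1}-k_i$ plus either $b(I)$ or $\beta(I)$. By Lemma \ref{box}(i), the mean of $|Du_{i+1}-Du_i|$ over $R^\circ(I)$ is $O(G)$. For a nonincreasing weight $\Omega$, test \eqref{cartan} with $\sum\Omega(G(I))\phi_I$, the sum being over interior $I$. We get
\begin{multline}\label{test}
\sum|I|\,\Omega(G)(2f_i-f_{i-1}-f_{i+1})\\
\ls\sum_{I,J}|I|\min\{G(I),G(J)\}\,|\Omega(G(I))-\Omega(G(J))|+\sup G\,\Omega(G).
\end{multline}
Here $I,J$ have overlapping $R^\circ$, and the last term comes from \eqref{bdry}. We will use the following elementary fact: if $Y_0\le Y$, $Y_q=0$ and $2Y_i-Y_{i-1}-Y_{i+1}\le Y$ for $0<i<q$, then $Y_i\ls Y$.

First take $G=k_{i+1}-k_i+b$ and $\Omega=L^K$. For $G\le G'$ we have
\[G\big(L(G)^K-L(G')^K\big)\ls(G'-G)L(G')^{K-1}.\]
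So the right side of \eqref{test} is $O(S_{K-1}(b)+\Phi_K(\sigma))$. Always $\Omega(G)\le L(b)^K$. If $k_{i+1}-k_i\le bL(b)$, then $L(b)^K-\Omega(G)\ls L(b)^{K-2/3}$. Otherwise $|f_i|\ls b/L(b)+\epsilon$ by Lemma \ref{box}(ii). In both cases Lemma \ref{box}(iii) gives
\[
L(b)^K|f_i|\le\Omega(G)f_i+C\Phi_{K-2/3}(b)+CL(b)^K\epsilon .
\]
Hence the elementary fact bounds $Y_i=\sum|I|L(b)^K|f_i|$ by the right side of \eqref{f1}. Finally $\Phi_K(f)\ls fL(b)^K+\Phi_K(b^2)$, and \eqref{f1} follows.

Next take $G=k_{i+1}-k_i+\beta$ and $\Omega(G)=\min\{1,T^{-1}\log_+(\sigma/G)\}$. The right side of \eqref{test} is $O((S_0(\beta)+\sigma)/T)$. Where $\Omega<1$ we have $k_{i+1}-k_i\ge\sigma\exp(-T)/2$, and so $|f_i|\ls\exp(T)b^2/\sigma+\epsilon$. The same argument with $Y_i=\sum|I||f_i|$, together with \eqref{b}, gives \eqref{f2}.

\medskip
\emph{Step 5. Summation.} If $b\le\sigma/L(b)$, then $\Phi_K(b^2/\sigma)\ls\Phi_{K-1}(b)$. Otherwise $L(b)\ls L(\sigma)$, and the first estimate in \eqref{b} applies. So \eqref{b}, \eqref{lin} and \eqref{f1} give
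\[S_{K-1/2}(b)\ls S_{K-2/3}(b)+\Phi_K(\sigma).\]
The sums are finite and $b\ls\psi$ is small. Therefore
\begin{equation}\label{sumb}
S_{p+3/2}(b)\ls\sigma L(\sigma)^{p+2}.
\end{equation}
It follows that $S_0(\epsilon)\ls\psi^{1/12}\sigma$. For large $T$, \eqref{lin} and \eqref{f2} then give
\[S_0(\beta)\ls\sigma\big(T^{-1}+\exp(T)\psi^2+\psi^{1/12}\big).\]
If $y$ lies in a drift leaf, then $\sum_{I\ni y}\beta(I)\ge c\lambda\sigma$. By the choice of $T$ and $\psi$, the drift leaves therefore have total length at most $\tau$.

\medskip
\emph{Step 6. Conclusion.} The part of $M$ in $\mathbf T(I_0)$ lies over the sets $R^\circ(I)$, $I\in\cT$, or in the tubes of the leaves. The leaves of the last generation contribute as little as we like, since $a$ is bounded and their tubes have small area.

Let $I$ be interior, and in case (F) suppose $b\le\sigma L(\sigma)^{-2}$. By Lemma \ref{split}, near $R^\circ(I)$ the varifold splits into pieces, each within $CbL(b)^{1/2}$ of a graph $\gamma+\ell_j$. This graph is within $C\sigma\kappa|I|$ in $C^2$ of a minimal graph. In case (F) every piece has fewer than $Q$ sheets, since $k_Q-k_1\approx\sigma$. So $R^\circ(I)$ contributes at most $C(1+\cC)|I|\Phi_{p+1/2}(b)$. In case (N) the same holds for non-interior $I$, by (a). By \eqref{sumb}, the total is at most $C(1+\cC)L(\psi)^{-1}\sigma L(\sigma)^{p+2}$.

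In case (N), use \eqref{C} for the drift leaves, and for a ball of radius $C\tau|I|$ around $P(I)$ in each thin leaf. This costs $C\tau\cC$. Cover the rest of each thin leaf by $C\tau^{-3}$ balls of radius $\tau|I|/2$ whose doubles avoid $P(I)$. These are the $B^i$.

In case (F), put into $\cI$ a disc of radius $10|I|$ and height $A_1\sigma|I|$ for each drift leaf. For each thin leaf with $P(I)\ne\emptyset$, put into $\cI$ a disc of radius $C\tau|I|$ around a pinched point. By Lemma \ref{mono}(ii),(iv) and the logarithmic estimate in \eqref{cacc}, it has height $C\sigma|I|L(\tau)^{-1/2}$. Thus $\sum_\cI H'\le\eps\sigma$ for small $\tau$. Cover the rest of each thin leaf by discs of radius $4\tau|I|$ and height $A_1\sigma|I|$ away from $P(I)$. These are deficient, and go into $\cG$.

There remain the sets $R^\circ(I)$ with $I$ not interior or $b>\sigma L(\sigma)^{-2}$. By \eqref{bdry} and \eqref{b}, these intervals have total length $O(L(\sigma)^4)$. Fix a small $r_1$ depending on $\FF_0$. Suppose that $\Theta(X,r_1|I|)\ge Q-\sigma^2$ at a point near $R^\circ(I)$ with $|t-t_I|\le A_1\sigma|I|$. Lemma \ref{mono}(iv) then bounds the nearby oscillation of $h$ by $C\sigma(r_1+\psi)|I|$. This contradicts $k_Q-k_1\approx\sigma$. So $R^\circ(I)$ is covered by boundedly many deficient discs of radius $4r_1|I|$, which we put into $\cG$. They have bounded overlap. Lemma \ref{omega} now gives the estimate for $\omega$.
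\end{proof}

\section{Blow-up limits and harmonic measure}\label{sec:blow}

Let $V_n$ be flat over $D_1$ with $Q$ sheets and $\sigma_n,\kappa_n\to0$. Pass to a subsequence such that, on $D_{7/4}$, $w_j/\sigma_n\to v_j$ weakly in $W^{1,2}$ and $\mathfrak e/\sigma_n^2$ converges to a measure $\mathfrak e_\infty$.

By \eqref{eqh}, the average $\bar v$ of the $v_j$ is harmonic. By \eqref{om}, $U=v_Q-v_1\ge0$ is subharmonic, and $\omega_n/\sigma_n\to\omega_\infty:=\Delta U$. Put
\[m(z,r)=\sup_{D_r(z)}U .\]
Solving a Dirichlet problem gives minimal graphs $\gamma_n'=\gamma_n+\sigma_n(\bar v+o(1))$ in $C^2(D_{3/2})$. By \eqref{cacc},
\begin{equation}\label{height}
\limsup_n\ \sigma_n^{-1}\sup_{M_n\cap(D_r(z)\times\RR)}|x_3-\gamma_n'|\ls m(z,2r).
\end{equation}
By Lemma \ref{mono}(iii), for $z\in D_{5/4}$ and $r\le\frac14$ the limit
\[
\cW((z,t),r)=\lim_n\sigma_n^{-2}\big(\Theta_n((z,\sigma_nt),r)-Q\big)
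\]
exists locally uniformly and is continuous. By Lemma \ref{mono}(ii) it is nondecreasing in $r$. So $\cW_0(z)=\cW((z,\bar v(z)),0+)$ is upper semicontinuous. We will use the identity
\begin{equation}\label{zero}
\int\tfrac12\chi(|z|^2)|p|^2+\chi'(|z|^2)(p\cdot z)^2\,dz=0,
\end{equation}
which holds over any half-plane whose boundary contains $0$.

\begin{lemma}\label{weiss}
\begin{enumerate}[(i)]
\item If $\cW((z,t),0+)>-\infty$, then $t=\bar v(z)$ and $m(z,r)=O(r^{\alpha_0})$ for a fixed $\alpha_0>0$.
\item $\cW((z,\bar v(z)),r)\ge-C(r+m/r+m^2/r^2)$ for small $r$, where $m=m(z,4r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H(r)=\sup_{D_r(z)}\max_j|v_j-t|$. Lemma \ref{mono}(iv) and \eqref{cacc} give $H(r/4)^2\le CH(Rr)^2/\log R+O(r^2)$. Iterating with a large fixed $R$ proves (i).

For (ii), apply \eqref{cacc} with center $\gamma'_n$ and use \eqref{height}. On $D_r(z)$, the measure $\mathfrak e_\infty$ differs from $\frac Q2|D\bar v|^2dz$ by $O(m^2+mr)$. Now use Lemma \ref{mono}(iii) and \eqref{zero}.
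\end{proof}

The next lemma is about subharmonic functions only. We use Wolff's theorem \cite[Theorem 1 and Remark (1)]{Wo}: \emph{if a domain of the Riemann sphere has complement of positive capacity, then its harmonic measure is carried by a set of $\sigma$-finite length.}

\begin{lemma}\label{sub}
\begin{enumerate}[(i)]
\item $\omega_\infty\{z:m(z,r)=o(r)\}=0$.
\item Suppose that $m(z,r)=O(r^\alpha)$. Call $r$ \emph{good} if $m(z,200r)\le C_\alpha\,\omega_\infty(D_r(z))$, for a suitable constant $C_\alpha$. Then either $m(z,r)=O(r^3)$, or there are arbitrarily small good radii. If $m(z,r)/r$ is unbounded, there are good radii $r\to0$ with $m(z,200r)/r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E$ be a compact subset of this set. Since $U$ is bounded, $\omega_\infty$ does not charge polar sets, so we may assume that $E$ is not polar. In a disc containing $E$, write $U=\mathfrak h-G\omega_\infty$, with $\mathfrak h\ge0$ harmonic and $G$ the Green operator. Inside a circle around $E$ we have $\mathfrak h=G\lambda$ for a measure $\lambda$ on that circle.

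The two potentials agree on $E$, so $\omega_\infty$ and $\lambda$ have the same balayage onto $E$. Balayage leaves in place the mass at regular points of $E$ \cite[Chapter IV]{La}. Hence $\omega_\infty|_E$ is at most the balayage of $\lambda$. This is absolutely continuous with respect to harmonic measure of the unbounded component of the complement of $E$.

By Wolff's theorem, $\omega_\infty|_E$ is carried by a set of $\sigma$-finite length. But $\omega_\infty(D_r(z))\ls m(z,2r)=o(r)$ on $E$. So $\omega_\infty(E)=0$.

(ii) Fix $\theta<\frac1{800}$ with $\theta^\alpha<\frac13$. Put $a_k=m(z,\theta^k)$ and $q_k=a_{k+1}/a_k$. Write $U=\mathfrak h-G\omega_\infty$ on $D_{4\theta^k}(z)$. By Harnack's inequality and averaging over $D_{\theta^{k+1}}(z)$,
\[
a_k\le\tfrac53\mathfrak h(z)\le\tfrac53a_{k+1}+C_\theta\,\omega_\infty(D_{4\theta^k}(z)).
\]
So $4\theta^k$ is good whenever $q_{k-1}\ge\theta^4$ and $q_k\le\frac13$.

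Unless $m=O(r^3)$, there are arbitrarily large $k$ with $q_{k-1}\ge\theta^4$. The first $k'\ge k$ with $q_{k'}\le\frac13$ exists because $m=O(r^\alpha)$. It gives a good radius, and $a_{k'}\theta^{-k'}\ge a_k\theta^{-k}$. For the last assertion, start from the record values of $a_k\theta^{-k}$.
\end{proof}

\begin{lemma}[\textbf{Almost every contact point is a junction}]\label{fan}
For $\omega_\infty$-almost every $z$ with $\cW_0(z)>-\infty$ there are radii $r_k\to0$ such that $s_k=m(z,r_k)/r_k$ satisfies
\[
\inf s_k>0,\qquad s_kr_k\le C_z\,\omega_\infty(D_{r_k/2}(z)),\qquad\cW_0(z)/s_k^2\to0 .
\]
Moreover there is a fan $\FF_0$ as in case {\rm(F)} with the following property. Rescale $V_n$ by $r_k$ about $z$, use the center $\gamma_n+\sigma_n\bar v(z)$, and rotate suitably about the vertical. Then for every $\eps$, for large $k$ and then all large $n$, the hypotheses of Proposition \ref{junction}{\rm(F)} hold with $\sigma=s_k\sigma_n$.
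\end{lemma}

\begin{proof}
By Lemma \ref{sub}(i) we may assume $\limsup m(z,r)/r>0$. We may also assume that $\cW_0$ is $\omega_\infty$-approximately continuous at $z$. Choose $r_k$ realizing the upper limit if it is finite, and nearly realizing record values otherwise. Then $\inf s_k>0$, and $\limsup_km(z,Rr_k)/m(z,r_k)\ls R$ for every $R\ge1$.

So $(v_j(z+r_k\,\cdot)-\bar v(z))/(s_kr_k)$ subconverges on $\RR^2$ to some $v_j'$. By subharmonicity $U'=v_Q'-v_1'\not\equiv0$. By a diagonal argument, $v'$ is itself a blow-up limit of rescalings of the $V_n$. Let $\cW'$ be its density, and put $w'=\lim\cW_0(z)/s_k^2$.

Continuity and monotonicity of $\cW$ give $\cW'\le w'$ everywhere, and $\cW'(0,\cdot)\equiv w'$. By Lemma \ref{mono}(ii), $v'$ is homogeneous of degree one. Hence $\Delta U'$ is nonzero and homogeneous. This gives the second inequality. It also shows that $D_{r_k}(z)\setminus D_{r_k/2}(z)$ carries a definite fraction of $\omega_\infty(D_{r_k}(z))$. Approximate continuity now yields a second point $X_2$, not over the origin, with $\cW'(X_2,\cdot)\equiv w'$.

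So $v'$ is a fan whose axis passes through $0$ and $X_2$. Along the diagonal sequence, Lemma \ref{mono}(ii) at these two points gives $\int|\nabla g|^2d\mu=o(\sigma^2)$ locally off the axis. There the sheets converge strongly, and $\mathfrak e'_\infty=\frac12\sum|Dv_j'|^2dz$. By \eqref{cacc}, a bounded strip of width $s$ about the axis has $|\mathfrak e_\infty'|$-measure $O(s)$. So this formula holds everywhere, and \eqref{zero} gives $w'=0$.

Suppose that all half-planes on one wing coincide. At a point of that half-plane, $\cW'$ vanishes for small radii, and hence for all radii. Then $v'$ is a cone about a third point off the axis, so it is a plane. This contradicts $U'\not\equiv0$. Thus $v'$ is a fan as in case (F). The hypotheses of the proposition follow from the convergence, \eqref{height} and $\cW'\le0$.
\end{proof}

\section{The optimal a priori estimate}\label{sec:proof}

Statement $(\mathrm P_1)$ follows from Allard's theorem and Schauder estimates. Let $Q\ge2$, assume $(\mathrm P_{Q-1})$, and put $p=10(Q-2)$.

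Let $V$ be flat with $Q$ sheets over a disc $\DD$ of radius $r$. A \emph{child} of $\DD$ is a disc $\DD'$ of radius at most $r/2$, with $2\DD'\subset\frac32\DD$, over which $V$ is flat with data satisfying
\[
\sigma/C\le\sigma'\le1,\qquad|D(\gamma'-\gamma)|+r|D^2(\gamma'-\gamma)|\le C\sigma .
\]
All families of children below are finite.

\begin{lemma}\label{step1}
There are $c,C>0$ such that, for small $\sigma$ and $\kappa$, there are families $\cI,\cG$ of children with
\begin{gather*}
\cK\Big(\DD\setminus\bigcup_\cI\tfrac15\DD'\setminus\bigcup_\cG\DD'\Big)\le C(1+\cC)HL(\sigma)^{p+2},\\
\sum_\cI H'\le H/8,\qquad\sum_\cG H'\le CHL(\sigma)^4,\qquad\sum_\cG\omega(\tfrac32\DD')\le CH .
\end{gather*}
The discs of $\cG$ are $c$-deficient and have $\sigma'\le C\sigma$.
\end{lemma}

\begin{proof}
Arguing by contradiction, it suffices to prove this for the tail of a sequence as in Section \ref{sec:blow}, with constants depending on the sequence.

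The set $Z=\{z\in\overline{D_1}:\cW_0\ge0\}$ is compact. By Lemma \ref{fan} and the Vitali--Besicovitch theorem, $\omega_\infty$-almost all of $Z$ is covered by small disjoint discs $\overline{D_{r_k/2}}(z)$ to whose doubles Proposition \ref{junction}(F) applies. We may take its $\eps$ as small as we like, depending on $z$. So the resulting discs of type $\cI$ have total height at most $\sigma_n/16$.

The rest of $Z$ lies in an open set of arbitrarily small $\omega_\infty$-measure. By Lemmas \ref{weiss}(i) and \ref{sub}(ii), each of its points is the center of arbitrarily small discs with $m(z,200s)\ls\omega_\infty(D_s(z))+s^{5/2}$. Select disjoint ones such that the $D_{5s}(z)$ cover. By \eqref{height}, $D_{25s}(z)$ is a child with center $\gamma_n'$ and height $C\sigma_n(m(z,200s)+s^{5/2})$. These heights add up to at most $\sigma_n/16$.

Finitely many of the open discs of the two kinds cover $Z$. We keep only those. Let $Z'$ be the compact part of $\overline{D_1}$ that they do not cover. By Lemma \ref{weiss}(i), $\cW(\cdot,0+)<0$ on $Z'\times[-1,1]$. So $\cW(\cdot,r_1)\le-c$ on a neighborhood of this set, for some $c>0$ and all small $r_1$. Hence $Z'$ is covered by finitely many deficient discs of radius $4r_1$ and height $\sigma_n$.
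\end{proof}

\begin{lemma}\label{step2}
Given $c,\delta,\eps\in(0,1)$, there is $C$ such that the following holds. If $\DD$ is $c$-deficient and $\sigma,\kappa$ are small enough, then there is a family of children with
\begin{gather*}
\cK\Big(\DD\setminus\bigcup\tfrac15\DD'\Big)\le C(1+\cC)HL(\sigma)^{p+3},\\
\sum H'(\sigma/\sigma')^\delta\le\eps\,\omega(\tfrac32\DD),\qquad H'\le CL(\sigma)^2\,\omega(\tfrac15\DD').
\end{gather*}
\end{lemma}

\begin{proof}
Again it suffices to treat the tail of a sequence. Now $\cW_0\le-c$ on $\overline{D_1}$. By Lemma \ref{weiss}(ii), $m(z,r)\ge c'r$ for small $r$. Put $\alpha=\delta/2$. We attach a small disc $D_r(z)$ to each $z\in\overline{D_1}$, according to three cases.

\emph{Case 1: $m(z,r)=O(r)$.} Then $\cW_0(z)>-\infty$ by Lemma \ref{weiss}(ii). These points form an $\omega_\infty$-null set, since Lemma \ref{fan} would give $\cW_0(z)=0$. Take a good radius such that $D_r(z)$ lies in an open set of very small $\omega_\infty$-measure.

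\emph{Case 2: $m(z,r)=O(r^\alpha)$, but $m(z,r)/r$ is unbounded.} Take a good radius with $m(z,200r)\ge Nr$, where $N$ is large.

\emph{Case 3: all other points.} Take a small $r$ with $m(z,r)\ge r^\alpha$.

Pass to a finite subcover. In each of Cases 1 and 2, select disjoint discs such that the $D_{5r}(z)$ cover the others. Use the $D_{25r}(z)$ as children, with center $\gamma_n+\sigma_n\bar v(z)$ and height $C\sigma_n(m(z,200r)+r)$. If there are any such children, then $\omega_\infty(D_{3/2})>0$. By goodness, their contribution to the sum is at most $\frac\eps2\omega_n(D_{3/2})$ for large $n$. In Case 1 this is because the open set has small measure, and in Case 2 because of the factor $N^{-\delta}$.

It remains to treat a disc $D_r(z)$ of Case 3. We drop the index $n$. For $z'\in D_r(z)$, let $G_k$ be the average of $u_Q-u_1$ against a smooth kernel of scale $2^{-k}$ supported in $D_{2^{-k}}(z')$. Choose the kernel radial with respect to the constant coefficient operator $\dv(D\cA(D\gamma(z'))D\,\cdot)$. If $2^{-k_0}\approx8r$, then subharmonicity gives $G_{k_0}\ge c_1r^\alpha\sigma$.

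The difference of two consecutive kernels is this operator applied to a compactly supported function $\zeta$, with $|\zeta|+2^{-k}|D\zeta|\ls1$. So \eqref{om} and \eqref{cacc} give
\[
|G_k-G_{k+1}|\ls\omega(D_{2^{-k}}(z'))+\kappa2^{-k}\sigma+2^k\sigma^2 .
\]
Define $k_1$ by $2^{-k_1}\approx R\sigma$, where $R\gg r^{-\alpha}$ is fixed. Then one of the following holds:
\begin{enumerate}[(a)]
\item $\omega(D_{2^{-k}}(z'))\ge c_2r^\alpha\sigma/k^2$ for some $k\in[k_0,k_1]$;
\item $G_k\ge c_1r^\alpha\sigma/2$ for all $k\in[k_0,k_1]$.
\end{enumerate}

From all the discs occurring in (a), select disjoint ones whose $5$-fold dilates cover the others. Use their $25$-fold dilates as children, with center $\gamma$ and height $\sigma$. Since $k\ls L(\sigma)$, the last inequality of the lemma holds. Also
\[
H'(\sigma/\sigma')^\delta\ls\sigma2^{-\delta k}\ls k^22^{-\alpha k}\omega(D_{2^{-k}}(z')).
\]
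If the radii $r$ were chosen small enough, the sum is at most $\frac\eps2\omega(D_{3/2})$.

Cover the points satisfying (b) by dyadic squares, starting with side $2^{-k_0}$. Subdivide a square $S$ when $\int_{10S}|\nabla h|^2d\mu>\sigma^2L(\sigma)^{-2}$. Keep only squares containing a point with (b), and stop at side $2^{-k_1}$. By \eqref{cacc}, $O(L(\sigma)^3)$ squares occur in all.

A square of the last size contributes $O(\cC R\sigma)$ by \eqref{C}. Consider any other square that is not subdivided. By the Poincar\'e inequality and Lemma \ref{split}, the values of $h$ near it lie within $C\sigma L(\sigma)^{-1/2}$ of $Q$ constants. By (b), the extreme constants are much farther apart than this. So $V$ splits there into pieces with fewer than $Q$ sheets. By $(\mathrm P_{Q-1})$, the square contributes $O((1+\cC)\sigma L(\sigma)^p)$.
\end{proof}

\begin{proposition}\label{flat}
$(\mathrm P_Q)$ holds for every $Q$.
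\end{proposition}

\begin{proof}
Choose $\delta$ with $C^\delta\le2$ for the constant $C$ of Lemma \ref{step1}. Apply Lemma \ref{step2} with $\eps=1/(8C)$ to the discs of $\cG$. Define the \emph{weight} of a disc as $\mathsf w=H\sigma^{-\delta}$. We obtain $\sigma_1>0$ such that every disc with $\sigma,\kappa\le\sigma_1$ has children satisfying
\begin{equation}\label{one}
\cK\Big(\DD\setminus\bigcup\tfrac15\DD'\Big)\ls(1+\cC)HL(\sigma)^{p+7},\qquad\sum\mathsf w'\le\tfrac12\mathsf w .
\end{equation}
The children in $\cI$ have total height at most $H/8$. The others satisfy $H'\ls L(\sigma)^2\omega(\frac15\DD')$.

We iterate this construction. A change of center alters $|A_\gamma|$ by $O(\sigma/r)$ on $\frac32\DD$, and this disc contains all the descendants of $\DD$. So the changes of center cost $O(H)$ for each subdivided disc. Fix $\sigma_2\ll\sigma_1$. A disc with slope greater than $\sigma_2$ is not subdivided. By \eqref{C} it contributes $O(\cC H)$.

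\emph{Step 1. A rough estimate.} We claim that for $\sigma\le\sigma_2$ and $\kappa\le2\sigma_1$,
\begin{equation}\label{rough}
\cK(\DD)\ls(1+\cC)\,\mathsf w .
\end{equation}
When the tilt of a disc exceeds $\sigma_1$, cover it by a bounded number of smaller discs, and rotate $\RR^3$ so that each has tilt at most $\sigma_1/2$. This multiplies the weight by an absolute constant and changes $\cK$ by $O(H)$. Along each branch it happens at most once in $\sigma_1/(C\sigma_2)$ generations. So for small $\sigma_2$ the total weights of the generations still decay geometrically.

Once the radius of a disc is much smaller than $\rho$, either $a=0$ over it, or $V$ is a multiple of a single minimal graph there. In both cases $\cK\ls H$. Summing \eqref{one} proves \eqref{rough}.

\emph{Step 2. The logarithmic estimate.} Start from a disc $\DD_*$ with slope $\sigma_*\le\sigma_2$ and tilt at most $\sigma_1/2$, and write $L=L(\sigma_*)$. This time we do not rotate, so a single measure $\omega$ serves for all descendants. We also stop at discs whose tilt exceeds $\sigma_1$, and we stop after $CL$ generations, when the total weight is at most $H_*$. Every disc that occurs has $L(\sigma)\ls L$.

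In each generation, consider the children that are not of type $\cI$. By Vitali's lemma we may keep a subfamily for which the $\frac15\DD'$ are disjoint and the $\DD'$ cover all the discarded $\frac15\DD'$. If $h_n$ is the total height of generation $n$, then
\[
h_{n+1}\le h_n/8+CL^2\omega(\tfrac32\DD_*)\le h_n/8+CL^2H_* .
\]
Hence $\sum h_n\ls L^3H_*$. The terms \eqref{one} and the discs of large slope therefore contribute $O((1+\cC)H_*L^{p+10})$.

For the remaining discs we use \eqref{rough}. The last generation has weight at most $H_*$. If a disc is stopped because of its tilt, then the slopes of its ancestors add up to at least $c\sigma_1$. By \eqref{one}, the stopped descendants of any disc $\DD$ have total weight at most $\mathsf w(\DD)$. So the discs stopped because of their tilt have total weight at most $C\sum_\DD\sigma(\DD)\mathsf w(\DD)\ls\sum h_n$. This proves $(\mathrm P_Q)$.
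\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We use $\Theta$ with $\gamma=0$. Let $\mathcal V(\theta)$ be the class of $(V,O,\rho)$ such that $\Theta(X,r)\le\theta$ whenever $B_r(X)\subset O$. By monotonicity and Fatou's lemma as $\rho\to0$, it suffices to show that $\cC$ is bounded on each $\mathcal V(\theta)$. For $\theta<1$ this is trivial.

Suppose it fails for some $\theta$, and let $\Theta_0$ be the infimum of such $\theta$. Take $V_n\in\mathcal V(\Theta_0+\frac1n)$ with $\cC_n\to\infty$. Rescale so that $B_2\subset O_n$ and $\int_{B_1}a_n\,d\mu_n\ge\cC_n/2$. After passing to a subsequence, $V_n$ converges in $B_2$ to a stationary integral varifold $V$, and $a_n\mu_n/\cC_n$ converges to a measure $\mathfrak m\ne0$. By \eqref{C}, $\mathfrak m$ has no atoms.

Near a point where $V$ has density less than $\Theta_0$, the $V_n$ lie in a fixed class $\mathcal V(\theta)$ with $\theta<\Theta_0$. So $\mathfrak m=0$ there. Near a point of density $\Theta_0$, the varifold $V$ is a cone. The points of density $\Theta_0$ form its spine, which is a point, a line or a plane.

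A point has no $\mathfrak m$-measure. If the spine is a line, then $V$ is a fan, and Proposition \ref{junction}(N) applies at a fixed small scale. The balls $B^i$ contribute an amount bounded independently of $n$, by the definition of $\Theta_0$. Since $\eps$ is arbitrary, $\mathfrak m=0$ nearby. If the spine is a plane, then the $V_n$ are flat with slopes tending to $0$, and $\mathfrak m=0$ nearby by Proposition \ref{flat}.

Thus $\mathfrak m=0$, which is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{flatintro} and Corollary \ref{cor}}]
Theorem \ref{main} bounds $\cC$ in the interior. Apply Proposition \ref{flat} on finitely many discs covering $D_1$, and let $\rho\to0$. This proves Theorem \ref{flatintro}.

On a smooth minimal surface, $\int\nabla[\phi(X,T_XM)]\,d\mu=0$. The chain rule and Theorem \ref{main} give the inequality in (1), and it passes to varifold limits. Statement (2) is Theorem \ref{main} after scaling.
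\end{proof}

\begin{remark}\rm
The constant $C(\Lambda)$ comes from compactness and is not explicit, and we do not expect the power of the logarithm in Theorem \ref{flatintro} to be optimal. The proof uses dimension two in Lemma \ref{split} and in Wolff's theorem, and codimension one in the ordering of the sheets. We leave open whether Theorem \ref{main} holds in higher dimension or codimension.
\end{remark}

\end{document}
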